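\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tor}{\mathbb T^n}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\ee}{\mathsf e}
\newcommand{\mm}{\mathfrak m}

\begin{document}

\title[Non-uniqueness from rest in the energy class]{Inverse energy cascade and non-uniqueness from rest for the Navier--Stokes equations on a closed manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a nonzero weak solution of the unforced incompressible Navier--Stokes equations with zero initial datum in the energy class $L^\infty_tL^2_x\cap L^2_tH^1_x$. The domain is a closed, real-analytic, locally homogeneous manifold of high dimension. A finite amount of energy arrives from infinite frequency at the initial time. We first build an inverse cascade driven by a very small force, and then replace that force by smaller copies of the cascade.
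\end{abstract}

\maketitle

\section{Introduction}

We consider the Navier--Stokes equations on a closed Riemannian manifold $M$,
\begin{equation}\label{NS}
\begin{cases}
\partial_tu+\nabla_uu+\nabla p=\Delta_Mu,\\
\dv u=0,\\
u|_{t=0}=u_0,
\end{cases}
\end{equation}
where $\Delta_M=-\nabla^*\nabla+\iota\operatorname{Ric}$. The values $\iota=-1,0,1$ give the Hodge, Bochner and deformation Laplacians, and our results hold for each of them. An \emph{energy-class solution} is a distributional solution with $u(0)=u_0$ and
\[
u\in C_w([0,\infty);L^2)\cap L^\infty(0,\infty;L^2)\cap L^2_{\rm loc}([0,\infty);H^1).
\]
A Leray--Hopf solution also satisfies the energy inequality, which forces it to coincide with the classical solution while the latter exists. It is natural to ask whether the regularity alone is enough:
\begin{center}
{\it Can an unforced fluid at rest start to move with finite energy and finite dissipation?}
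\end{center}

Cheskidov, Dai and Palasek \cite[Conjecture 1.5]{CDP2} conjectured that it can on $\mathbb T^3$, and proved this for a dyadic model. Cheskidov and Liu \cite{CL} obtained the corresponding energy jump for a passive scalar with a prescribed singular drift. We answer the question for \eqref{NS} on a suitable manifold.

\begin{theorem}[Energy jump from rest]\label{main}
There is a closed, connected, real-analytic, locally homogeneous Riemannian manifold $M$ with the following property. For every $\varepsilon>0$, \eqref{NS} has an energy-class solution with $u_0=0$ such that
\[
0<\limsup_{t\to0+}\|u(t)\|_{L^2}\le\sup_{t\ge0}\|u(t)\|_{L^2}\le\varepsilon .
\]
In particular, weak--strong uniqueness fails in the energy class.
\end{theorem}

The manifold fibers over a flat torus and carries a global orthonormal frame. We call a vector field \emph{invariant} if its components in this frame are constant on the fibers.

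\begin{theorem}[Branching from smooth data]\label{main2}
Let $u_0$ be a smooth, divergence-free, invariant field on $M$, and let $T>0$. Then \eqref{NS} has infinitely many energy-class solutions which are distinct on $[0,T]$.
\end{theorem}

These results do not settle the conjecture on $\mathbb T^3$. The dimension of $M$ is very large, and its curvature is essential. The conjecture also asks for smoothness at positive times, which we do not claim. The solution in Theorem \ref{main} necessarily violates the energy inequality.

\subsection{Comparison with Previous Results}

\mbox{}\smallskip

\noindent\textbf{Non-uniqueness from smooth data.}
Convex integration produces non-unique weak solutions on flat tori \cite{BV,CLuo}. So does the instantaneous blow-up of \cite{CDP1}, which builds on \cite{CP}. These constructions do not give finite dissipation. Convex integration reaches the energy class when $-\Delta$ is replaced by a small fractional power \cite{CDD,DR}.

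\medskip
\noindent\textbf{Non-uniqueness of Leray--Hopf solutions.}
The example of \cite{ABC} has a singular force, and those of \cite{HWY,HQSZ} have singular initial data. There the force or the datum supplies both the energy and the small scales. In Theorem \ref{main} both vanish.

\medskip
\noindent\textbf{Fluids on manifolds.}
On the hyperbolic plane, uniqueness fails because of harmonic gradients in $L^2$ \cite{CC}. This effect comes from spatial infinity and is absent on closed manifolds. The idea of designing a high-dimensional manifold to carry prescribed fluid dynamics is due to Tao \cite{Tao}, for the Euler equations; see also \cite{TdL}. Stretching on a hyperbolic torus bundle goes back to the dynamo of \cite{AZRS}.

\subsection{Overview of the Construction}

For invariant fields, \eqref{NS} reduces to a Navier--Stokes system on $\tor$ coupled to advected scalars by quadratic reactions. The scalars are arranged in chains $c_1,\dots,c_m$ obeying, roughly, $\partial_tc_j=\rho c_{j+1}$. Where $\rho$ is large, we can prescribe $c_1$ and read off the other components by differentiation. Only the last equation fails, and its error is tiny. This is the method of flat outputs from control theory \cite{FLMR}. Amplification of tiny forces is also central to the forced blow-up of \cite{OAI}, where it is done by unstable waves.

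The components $c_1$ store energy and exert a force on the base flow. We use them to drive a rapidly oscillating velocity and pressure, whose correlation carries the stored energy outward from a point. At time $t$ the energy occupies a ball of radius $\ell=t^{1/2}\log(1/t)$. The dissipation is finite because $\int_0\ell^{-2}dt<\infty$.

It remains to remove the tiny force. Seen from a larger scale, a completed cascade looks like a point source for one of the scalars. Such sources can cancel the force and stabilize the cascade, as in feedback control by finitely many actuators \cite{AT}. Each source is in turn replaced by a smaller cascade. The total energy of all generations is finite.

\section{Settings}

\subsection{Choice of parameters}

Let $n\ge10^5$ be a sufficiently large absolute constant, and set
\[
\eta=n^{-3},\qquad N=400n^6,\qquad L=n^8,\qquad m=n^{10},\qquad \ell(t)=t^{1/2}\log(1/t).
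\]
Implicit constants depend only on $n$ and on the number of derivatives taken. All times and length scales are small, depending only on $n$. A quantity is \emph{negligible} if it is $O(t^j)$ for every $j$. We fix a smooth nonincreasing $\chi$ with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. Let $\tor=\R^n/l_0\mathbb Z^n$, where $l_0=\log\frac{3+\sqrt5}2<1$, and let $G_t$ be its heat kernel.

\subsection{The manifold and the reduced system}

For $a\in\{1,2,3,4\}$ put $1^*=2^*=3$ and $3^*=4^*=1$. Let $a'\neq a$ be the index with $(a')^*=a^*$. Let $\kappa=(i,\epsilon,\varsigma)$ range over $\{1,\dots,n\}\times\{\pm1\}^2$. Let $\mathcal C$ be the Euclidean space of families $c=(c_{a\kappa})$ with $c_{a\kappa}\in\R^m$. We call $c_{a\kappa}$ a \emph{chain}, and the chains with a given $a$ form \emph{block $a$}. Let $S(c_1,\dots,c_m)=(c_2,\dots,c_m,0)$. For $w=(v,A)\in\R^n\times\R^4$ define
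\[
(K(w)c)_{a\kappa}=\alpha_{a\kappa}(w)c_{a\kappa}+A_aSc_{a\kappa},\qquad \alpha_{a\kappa}(w)=\epsilon v_i+\varsigma A_{a^*}.
\]
These matrices commute and are traceless. Equip $\R^{n+4}\times\mathcal C$ with the metric
\[
|dx|^2+|e^{-K(x)^T}dz|^2 .
\]
The maps $(x,z)\mapsto(x+x_0,e^{K(x_0)^T}z+z_0)$ form a transitive group of isometries.

The matrix $\operatorname{diag}(e^{l_0},e^{-l_0})$ is conjugate to $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, and $e^{l_0S^T}$ is conjugate to $I+S^T$. So each preserves a lattice. Pair the chains with opposite $\alpha_{a\kappa}$ and take tensor products of these lattices. This gives a lattice $\mathcal C_{\mathbb Z}\subset\mathcal C$ preserved by $e^{K(x_0)^T}$ for all $x_0\in l_0\mathbb Z^{n+4}$. We define $M$ as the quotient by $l_0\mathbb Z^{n+4}\ltimes\mathcal C_{\mathbb Z}$. The first $n$ coordinates of $x$, denoted by $y$, define a fibration $M\to\tor$.

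The fields $\partial_\mu=\partial_{x_\mu}$ and $E_c=(e^{K(x)^T}c)\cdot\partial_z$ descend to $M$ and give an orthonormal frame. An invariant field has the form $u=\sum w_\mu\partial_\mu+E_c$, where $U=(w,c)=(v,A,c)$ depends only on $(t,y)$. We call $W=(A,c)$ the \emph{fiber part} of $U$.

\begin{lemma}\label{reduce}
There is a constant diagonal matrix $\Gamma\ge0$ such that, with $\cL=\partial_t+v\cdot\nabla-\Delta+\Gamma$, equation \eqref{NS} for invariant fields becomes
\begin{equation}\label{sys}
\begin{cases}
\cL v+\nabla p=-\sum_{a,\kappa}\epsilon|c_{a\kappa}|^2e_i,\qquad \dv v=0,\\
\cL A_a=-\sum_\kappa c_{a\kappa}\cdot Sc_{a\kappa}-\sum_{b:\,b^*=a}\sum_\kappa\varsigma|c_{b\kappa}|^2,\\
\cL c=K(w)c .
\end{cases}
\end{equation}
The matrix $\Gamma$ is scalar on $v$, and its entry $\gamma_j$ on the $j$-th component of a chain depends only on $j$.
\end{lemma}

\begin{proof}
Write $K(x)=\sum x_\mu K_\mu$ and split $K_\mu^T=H_\mu+\Omega_\mu$ into symmetric and antisymmetric parts. Since $[\partial_\mu,E_c]=E_{K_\mu^Tc}$, the Koszul formula gives $\nabla_{\partial_\mu}\partial_\nu=0$ and
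\[
\nabla_{\partial_\mu}E_c=E_{\Omega_\mu c},\qquad \nabla_{E_c}\partial_\mu=-E_{H_\mu c},\qquad \nabla_{E_c}E_{c'}=\sum_\mu(H_\mu c\cdot c')\partial_\mu .
\]
Hence $\dv u=\dv v$, and $\nabla_uu$ has components $v\cdot\nabla w_\mu+c\cdot K_\mu c$ and $v\cdot\nabla c-K(w)c$.

Since $\Omega_\mu=0$ for $\mu\le n$, the operator $-\nabla^*\nabla$ equals $\Delta_y$ minus a constant matrix. This matrix is $(\operatorname{tr}H_\mu H_\nu)$ on $w$ and $\frac12\sum(K_\mu^TK_\mu+K_\mu K_\mu^T)$ on $c$. The Ricci operator is $-(\operatorname{tr}H_\mu H_\nu)$ on $w$ and $\frac12\sum[K_\mu^T,K_\mu]$ on $c$. Summing over the signs shows that $\operatorname{tr}H_\mu H_\nu=0$ for $\mu\ne\nu$. On a chain, each $K_\mu$ is a scalar or $S$. The claims about $\Gamma$ follow.
\end{proof}

By approximation, these identities hold in distributions. So energy-class solutions of \eqref{sys} give energy-class solutions of \eqref{NS}, and from now on we work on $\tor$. Let $Q(U)$ be the right side of \eqref{sys}. Then $U\cdot Q(U)=0$ and $|Q(U)|\lesssim|U||W|$. The \emph{residual} of $U$ is $\cL U-Q(U)$, taken modulo gradients in the $v$-component. We write $\Phi_t$ for the local smooth flow.

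\subsection{Building Blocks}

Let $\ee_a$ be the unit vector of the component $A_a$. We complete these vectors to an orthonormal basis $\mathcal B$ of the fiber space. For each $a,i,\varsigma,j$, we add the normalized sum and difference of the $j$-th coordinate vectors of the two chains $(i,\pm1,\varsigma)$ in block $a$.

A \emph{kicked solution} is a right-continuous path which is a smooth solution of \eqref{sys} except for finitely many smooth jumps $J$. The following proposition is the core of the paper.

\begin{proposition}\label{key}
There is $R_0>0$ such that the following holds for every integer $k\ge0$.

\smallskip\noindent
$(P_k)$\ \ Let $R\le R_0$, $y_0\in\tor$, $e\in\mathcal B$ and $|\mu|\le R^{n-0.1}$. Let $U_0$ be a smooth datum with $\|U_0\|_\infty\le R^{-0.1}$. Then there is a kicked solution $U$ on $[0,R^2]$ starting from $U_0$ with
\begin{gather}
U(R^2)=\Phi_{R^2}U_0+\mu G_{R^2}(\cdot-y_0)e+f,\qquad \|f\|_1+R^n\|f\|_\infty\le R^{\eta/4}|\mu|,\label{out}\\
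\sum\|J\|_2\le|\mu|^{1/n},\qquad \sum\|J\|_1\le2^{-k}|\mu|.\label{cost}
\end{gather}
\end{proposition}

We call one application of $(P_k)$ a \emph{shot}, and $|\mu|^{1/n}$ its \emph{cost}. Given a sequence of shots on disjoint time intervals, its \emph{skeleton} is the path which follows $\Phi$ during each shot and then jumps by $\mu G_{R^2}(\cdot-y_0)e+f$. The skeleton agrees with the kicked solution outside the shots.

\section{Basic Properties}

We use three standard estimates. Let $v$ be smooth and divergence free, and suppose that $|(\partial_t+v\cdot\nabla-\Delta)f|\le\beta(t)|f|+|g|$ with $\int\beta\lesssim1$. By Kato's inequality, $|f|$ is a subsolution.
\begin{itemize}
\item[(F1)] The propagator from time $t'$ to $t$ is bounded on $L^1$ and $L^\infty$. Its norm from $L^1$ to $L^\infty$ is $O((t-t')^{-n/2})$, independently of $v$ \cite{Nash}. A nonnegative damping term does not affect these bounds.
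\item[(F2)] For a smooth weight $\varpi(y)$,
\[
\frac d{dt}\int|f|e^\varpi\le\big(\beta+\|v\cdot\nabla\varpi\|_\infty+\|\Delta\varpi\|_\infty+\|\nabla\varpi\|_\infty^2\big)\int|f|e^\varpi+\int|g|e^\varpi .
\]
\item[(F3)] If $g=0$ and $|v|\lesssim1/r$, then a bound $|f|\le(1+|y|^2/r^2)^{j}$, $j\le L$, persists up to a constant for a time $O(r^2)$. This is the maximum principle.
\end{itemize}

\begin{lemma}\label{local}
Let $\Lambda\ge1$ and let $\Lambda^2t$ be small.
\begin{itemize}
\item[(i)] If $\|U_0\|_\infty+\sum\|J\|_\infty\le\Lambda$, then the kicked solution exists on $[0,t]$ and is bounded by $2\Lambda$.
\item[(ii)] If $D$ is the difference of two solutions bounded by $\Lambda$, then for $1\le p\le q\le\infty$,
\[
\|D(t)-e^{t\Delta}D(0)\|_q\lesssim\Lambda t^{\frac12-\frac n2(\frac1p-\frac1q)}\|D(0)\|_p .
\]
\end{itemize}
A residual $f$ changes such a solution by $O(t^{1/2}\|f\|_{L^\infty_{t,y}})$ in $L^\infty$.
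\end{lemma}

\begin{proof}
Let $\mathbb P$ be the Leray projection acting on $v$. On every $L^p$, $1\le p\le\infty$, we have $\|e^{t\Delta}\mathbb P\nabla\|\lesssim t^{-1/2}$ and $\|e^{t\Delta}\mathbb P\|\lesssim\log(1/t)$. From $L^p$ to $L^q$ there is the usual additional heat factor. The claims follow from Duhamel's formula. For $p<q$ we pass through finitely many intermediate exponents.
\end{proof}

To compare solutions with different jumps, we apply (ii) to one jump at a time.

The next lemma solves the chain equations. Let $\lambda=t^{-b}$ with $b>1/2$. We write $f=\cO(X)$ if $|\partial_t^j\nabla^if|\lesssim X\lambda^{2j+i}$ for all $i,j\ge0$. Fix a block $a$ and a field $w=(v,A)$ with $\dv v=0$, $v=\cO(\lambda)$ and $A_{a^*}=\cO(\lambda^2)$. Put $\cL_\kappa=\cL-\alpha_{a\kappa}(w)$. When $\cL$ acts on $\rho$ or $\theta_\kappa$ below, it carries the entry of $\Gamma$ for $A_a$ or the entry $\gamma_1$, respectively.

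\begin{lemma}[Chains]\label{chain}
Let $0<\nu<n/2$ and $\delta\ge\eta/4$. Let $\zeta=\cO(1)$ be a cutoff with support $Z\subset\{|y|\le2\ell(t)\}$. Let $\rho_1$ and $\sigma\ge0$ be smooth, with $\sigma=\cL\rho_1=0$ where $\zeta\ne1$. Let $0<\theta_\kappa\le t^{-n}$ be negligible where $\zeta\neq1$. Suppose that on $Z$ we have $\rho_1>0$ and
\begin{gather}
1/\rho_1=\cO(t^\nu),\qquad \nabla\log\theta_\kappa=\cO(\lambda),\qquad \partial_t\log\theta_\kappa=\cO(\lambda^2),\label{h1}\\
\lambda^2t^\nu\le t^\delta,\qquad \theta_\kappa^2\lambda^6\lesssim t^{\delta-1-4\nu},\qquad \sigma=\cO\big(t^{-\nu}\min\{\lambda^2,t^{-1-\delta/4}\}\big),\label{h2}\\
\cL\rho_1-\sigma=\cO(t^{\delta-1-\nu}),\qquad \mathcal R:=\sigma\rho_1+\sum_\kappa\theta_\kappa\cL_\kappa\theta_\kappa=\cO(t^{\delta-1-2\nu}).\label{h3}
\end{gather}
Then there are smooth $\rho=\rho_1+\rho'$ and chains $c_\kappa$ with $|c_\kappa|=\zeta\theta_\kappa$ such that
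\begin{equation}\label{chainres}
\Big|\cL\rho+\sum_\kappa c_\kappa\cdot Sc_\kappa\Big|+\sum_\kappa|\cL_\kappa c_\kappa-\rho Sc_\kappa|\lesssim t^{N+1}.
\end{equation}
Moreover, $\rho'=\cO(t^{3\delta/4-\nu})$ has zero initial data, and $\cL\rho'=\cO(t^{\delta/2-1-\nu})$ is supported in $Z$.
\end{lemma}

\begin{proof}
First fix any $\rho'=\cO(t^{3\delta/4-\nu})$, and put $\varepsilon=\lambda^2t^\nu$. For each $\kappa$, start from $d=(1,0,\dots,0)$ and apply $m$ times the map $d\mapsto\tilde d$ given on $Z$ by
\[
\tilde d_{j+1}=\frac{(\cL_\kappa(\theta_\kappa d))_j}{\rho\theta_\kappa}\quad(1\le j<m),\qquad \tilde d_1=\Big(1-\sum_{j\ge2}\tilde d_j^2\Big)^{1/2}.
\]
By \eqref{h1}, each application multiplies differences by $\cO(\varepsilon)$. The result is a unit vector $d_\kappa=d_\kappa[\rho]$ with $d_{\kappa,j}=\cO(\varepsilon^{j-1})$ and
\begin{equation}\label{dres}
\cL_\kappa(\theta_\kappa d_\kappa)-\rho S(\theta_\kappa d_\kappa)=\theta_\kappa\,\cO(\lambda^2\varepsilon^{m-1}).
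\end{equation}
Changing $\rho$ by $\cO(Xt^{-\nu})$ changes $d_\kappa$ by $\cO(\varepsilon X)$. Since $|d_\kappa|=1$,
\[
\sum_\kappa\theta_\kappa d_\kappa\cdot\cL_\kappa(\theta_\kappa d_\kappa)=-\sigma\rho_1+\mathcal R+\mathcal H[\rho],
\]
where
\[
\mathcal H[\rho]=\sum_\kappa\theta_\kappa^2\Big(|\nabla d_\kappa|^2+\sum_{j\ge2}(\gamma_j-\gamma_1)d_{\kappa,j}^2\Big)=\cO(t^{\delta-1-2\nu})
\]
by \eqref{h2}. Set $c_\kappa=\zeta\theta_\kappa d_\kappa$. The cutoff produces negligible errors, and $\delta(m-1)\ge N+3n+1$. Hence \eqref{dres} bounds the second term in \eqref{chainres}. It also shows that, up to $O(t^{N+1})$,
\begin{gather*}
\cL\rho+\sum_\kappa c_\kappa\cdot Sc_\kappa=\Big(\cL+\frac\sigma{\rho_1}\Big)\rho'+\mathcal M[\rho'],\\
\mathcal M[\rho']=\cL\rho_1-\sigma-\frac{\sigma\rho'^2}{\rho_1\rho}+\zeta\,\frac{\mathcal R+\mathcal H[\rho]}\rho .
\end{gather*}
The function $\mathcal M[\rho']=\cO(t^{\delta-1-\nu})$ is supported in $Z$. Changing $\rho'$ by $\cO(X)$ changes it by $\cO(t^{\delta/2-1}X)$.

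Let $\mathcal T$ be the forward solution operator of $\cL+\sigma/\rho_1$. Let $f=\cO(t^s)$ be supported in $Z$, with $s>-n/2-1$. We apply (F1), using the $L^1$ norm of $f$ before time $t/2$ and its $L^\infty$ norm afterwards. Together with interior regularity at scale $1/\lambda$, this gives $\mathcal Tf=\cO(t^{s+1}\log^n(1/t))$. Hence the iteration $\rho'\mapsto-\mathcal T\mathcal M[\rho']$, started from zero, stays in $\cO(t^{3\delta/4-\nu})$, and successive differences gain a factor $t^{\delta/4}$. Finitely many steps give \eqref{chainres}.
\end{proof}

\section{Estimate for the Principal Part}

We write $f\in\cS(s)$ if $|\partial_t^j\nabla^if|\lesssim t^{s-2j-i}$ for all $i,j\ge0$.

\begin{proposition}[Inverse cascade]\label{cascade}
Fix a block $a$ and a small $T>0$. Let $\bar v\in\cS(-1)$ be divergence free on $(0,2T]$, with $|\bar v|\lesssim t^{-0.1}$. There is a smooth field $V=(\partial_t\xi,\rho\ee_a,c)$, with $\dv\xi=0$ and $c$ in block $a$, such that:
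\begin{itemize}
\item[(i)] the residuals of $(\bar v,0,0)+V$ and $(\bar v,0,0)$ differ by $O(t^{N+1})$;
\item[(ii)] $\xi$, $c$ and $\cL\rho$ are supported in $\{|y|\le2\ell,\ t<2T\}$, where $\cL$ has drift $\bar v+\partial_t\xi$;
\item[(iii)] $\|\xi\|_{C^2}\lesssim t^{240}$, $|\partial_t\xi|\lesssim t^{-151}$ and $\|V\|_{C^1}\lesssim t^{-n/2}$;
\item[(iv)] as $t\to0$, $\|V(t)\|_1\to0$ uniformly in $\bar v$, and $\|V(t)\|_2^2\to\cE_0\in(0,T]$;
\item[(v)] $\|\cL\rho-\sigma\|_{L^1_{t,y}}\le T\mm(T)$, where $\sigma\ge0$ is independent of $\bar v$ and $\mm(T)=\iint\sigma\sim T^{n/4+1}\log^n(1/T)$ is continuous in $T$.
\end{itemize}
\end{proposition}

\begin{proof}
\textbf{The scalar $\rho$.}
Define
\[
\zeta_j=\chi\Big(\frac{|y|-\ell}t-j\Big)\chi\Big(\frac{t-T}{T^2}-j\Big)\in\cS(0),\qquad \sigma=t^{-n/4}\zeta_0 .
\]
Thus $\zeta_{j+1}=1$ on $\operatorname{supp}\zeta_j$. Let $\rho_0$ solve $\cL\rho_0=\sigma$ with drift $\bar v$ and zero data. By (F1) and interior regularity,
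\[
\|\rho_0\|_\infty+t^{-n/2}\|\rho_0\|_1\lesssim t^{1-n/4}\log^n(1/t),\qquad\rho_0\in\cS(-n/4).
\]
If $(t,y)\in\operatorname{supp}\zeta_3$, then during $[t-6t^2,t-5t^2]$ we have $\zeta_0=1$ on a ball of radius $t$ within distance $O(t)$ of $y$. The Gaussian lower bound at scale $t$ gives
\begin{equation}\label{lower}
\rho_0\gtrsim t^{2-n/4}\quad\text{on }\operatorname{supp}\zeta_3 .
\end{equation}

\textbf{The stored energy.}
Fix $0\le\varphi\in C_c^\infty(B_1)$ with $\|\varphi\|_2=1$, and put $\varphi_\ell=\ell^{-n/2}\varphi(y/\ell)$. Solve backward in time
\[
\tfrac12\cE'+\big(\ell^{-2}\|\nabla\varphi\|_2^2+\gamma_1\big)\cE+\int\sigma\rho_0\,dy=0,\qquad\cE(2T)=0.
\]
We have $\int_0\ell^{-2}dt<\infty$ and $0\le\int\sigma\rho_0\,dy\lesssim t\log^n(1/t)$. Therefore $0\le\cE\in\cS(0)$, and $\cE_0=\cE(0+)$ lies in $(0,T]$. Set $q_1=\cE\varphi_\ell^2$ and
\[
g=\sigma\rho_0+\tfrac12(\partial_t+\bar v\cdot\nabla)q_1+\gamma_1q_1-\cE\varphi_\ell\Delta\varphi_\ell .
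\]
The choice of $\cE$ makes $\int g\,dy=0$. Bogovskii's operator on the ball $|y|\le\ell+t$ gives $\Psi\in\cS(-n/2-2)$, supported in $\{\zeta_1=1\}$, with $\dv\Psi=g$.

\textbf{The energy flux.}
Write $e_i$ as the divergence of an antisymmetric matrix linear in $y$, and multiply this matrix by $\zeta_1$. Its divergence is a divergence-free field $Y_i\in\cS(-1)$, equal to $e_i$ where $\zeta_1=1$. With the phase $\vartheta=t^{-400}$, set
\[
\xi=\frac{t^{-150}}{\vartheta'}\sum_{i=1}^n\frac{\sin(i\vartheta)}iY_i,\qquad v=\bar v+\partial_t\xi,\qquad p=-2t^{150}\sum_{i=1}^n\cos(i\vartheta)\Psi_i .
\]
Regard
\[
\Xi=g+t^{-150}\sum_i\cos(i\vartheta)\,\partial_i\big(p+\tfrac12q_1\big)
\]
as a trigonometric polynomial in $\vartheta$. Its mean is $g-\dv\Psi=0$. Let $\partial_\vartheta^{-1}\Xi$ be its mean-free primitive, and define
\[
q_0=t^{50-n/2},\qquad q_2=-\frac2{\vartheta'}\partial_\vartheta^{-1}\Xi,\qquad q=q_0+q_1+q_2 .
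\]
The additional force needed in the $v$-equation is
\[
F=\nabla p+F_0,\qquad F_0=\cL\partial_t\xi+\partial_t\xi\cdot\nabla\bar v=O(t^{-560}).
\]
Both $F$ and $q_2$ are supported in $\{\zeta_2=1\}$ and are $O(t^{145-n/2})$ in $C^2_y$. So we may define, for $\kappa=(i,\epsilon,\varsigma)$,
\[
\theta_\kappa=e^{-(1-\zeta_2)\log^2t}\Big(\frac q{4n}-\frac{\epsilon F_i}4\Big)^{1/2},\qquad \rho_1=\rho_0-\xi\cdot\nabla\rho_0 .
\]
Then
\begin{equation}\label{forces}
-\sum_\kappa\epsilon(\zeta_3\theta_\kappa)^2e_i=F,\qquad\sum_\kappa\varsigma(\zeta_3\theta_\kappa)^2=0 .
\end{equation}

\textbf{The errors.}
We check the hypotheses of Lemma \ref{chain} with $w=(v,0)$, $\zeta=\zeta_3$, $\nu=n/4-2$ and $\delta=8$. The terms $\partial_t\xi\cdot\nabla\rho_0$ cancel in $\cL\rho_1$, so $\cL\rho_1-\sigma=O(t^{90-n/4})$. Where $\zeta_2\ne1$ we have $q=q_0$, and $\mathcal R=O(t^{47-n/2})$. Where $\zeta_2=1$,
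\[
\mathcal R=\sigma\rho_1+\tfrac12(\partial_t+v\cdot\nabla)q+\gamma_1q-\sum_\kappa\theta_\kappa\Delta\theta_\kappa+v\cdot F .
\]
Use the identity $\sqrt f\Delta\sqrt f=\frac12\Delta f-|\nabla f|^2/(4f)$. Dropping $q_2$ and $F$ changes $\sum\theta_\kappa\Delta\theta_\kappa$ by $O(t^{40-n/2})$, and what remains is
\[
\cE\varphi_\ell\Delta\varphi_\ell+\cE|\nabla\varphi_\ell|^2\frac{q_0}{q_0+q_1}.
\]
Since $|\nabla\varphi|^2\lesssim\varphi$, the last term is $O(\ell^{-n/2-2}q_0^{1/2})=O(t^{24-n/2})$. The terms $q_0'$, $\gamma_1q_0$, $\bar v\cdot\nabla p$ and $v\cdot F_0$ are smaller. So is every term which retains a factor $1/\vartheta'$. Therefore
\[
\mathcal R=\Xi+\tfrac12\vartheta'\partial_\vartheta q_2+O(t^{24-n/2})=O(t^{24-n/2}).
\]

Apart from the overall factors $t^{-n/2}$ and $t^{-n/4}$, all exponents above are absolute. By \eqref{lower} and $q\gtrsim q_0$, each derivative costs at most $t^{-C}$, with $C$ independent of $n$. Thus \eqref{h1} and \eqref{h3} hold for $\lambda=t^{-b}$ with $b$ a large absolute constant. Then \eqref{h2} holds if $n$ is large.

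Lemma \ref{chain} provides $\rho$ and $c$. By \eqref{forces}, the forces exerted by $c$ on $v$ and $A_{a^*}$ are exactly $F$ and $0$. This proves (i). We also have $\|c\|_2^2=\cE+o(1)$, while $\|\rho\|_2$ and $\|\partial_t\xi\|_2$ tend to zero as $t\to0$. The remaining claims follow from the stated bounds and supports.
\end{proof}

The substitution $(\rho,c_{\kappa,j})\mapsto(-\rho,(-1)^jc_{\kappa,j})$ gives a cascade with the opposite sign of $\rho$.

\section{Construction of Corrector}

Throughout this section we assume $(P_k)$. No constant depends on $k$. We first show that shots can imitate any very small jump of the fiber part.

\begin{lemma}\label{jump}
Let $\|U_0\|_\infty\le\tau^{-1/20}$, and let $g$ be smooth and fiber-valued with $\|g\|_\infty\le\tau^{12n^5}$. Then shots of total cost at most $\tau^2$ lead from $U_0$, in time $\tau$, to a state within $\tau\|g\|_1$ of $\Phi_\tau(U_0+g)$ in $L^\infty$.
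\end{lemma}

\begin{proof}
Let $h=\tau^{3n}$ and $R=h^{4/\eta}$, so that $\|g\|_1\le R^n$. Divide $\tor$ into cubes of side comparable to $h$. For each cube and each $e\in\mathcal B$, fire a shot of duration $R^2$ at the center, with $\mu$ equal to the integral of $g\cdot e$ over the cube. Fired consecutively, the shots take time $O(h^{-n}R^2)\le h^2$ and cost $O(h^{-n}R)\le\tau^2$. The jumps of the skeleton have total $L^\infty$ norm $O(1)$. By Lemma \ref{local}(i), every shot is therefore admissible.

By Lemma \ref{local}(ii), at time $h$ both the skeleton and $\Phi_h(U_0+g)$ equal $\Phi_hU_0+e^{h\Delta}g$ up to $O(h^{0.4}\|g\|_1)$ in $L^1$. At time $\tau$ they differ by $O(\tau^{-n/2}h^{0.4}\|g\|_1)$ in $L^\infty$.
\end{proof}

Shots do not act on $v$ directly. This is sufficient, because the large part of $v$ oscillates quickly.

\begin{lemma}[Tracking]\label{track}
Let $t_0=2^{-j_0}t_*$. Let $U_*$ be smooth on $[t_0,t_*]$, with residual bounded by $t^N$ and $\|U_*\|_{C^1}\le t^{-n}$. Suppose that its base part $v_*=\bar v+\partial_t\xi$ is divergence free, with
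\[
\int_{t_0}^{t_*}\|\bar v\|_\infty^2dt\le1,\qquad \|\xi\|_{C^2}(1+\|v_*\|_\infty)\le t .
\]
Then shots of total cost at most $t_*$ give a kicked solution $U$ starting from $U_*(t_0)$ such that $\|U(t)-U_*(t)\|_\infty\le t$ for $t=2^{-j}t_*$, $0\le j\le j_0$.
\end{lemma}

\begin{proof}
Divide each dyadic interval into equal steps $[t_i,t_{i+1}]$ of length $\tau\sim t^{30n}$. Write $U-U_*=(D_v,D_W)$. On each step we apply Lemma \ref{jump} with $g=-D_W(t_i)$. Thus, up to an error $\tau\|D_W(t_i)\|_2$ at the end of the step, $U$ follows the smooth solution restarted with $D_W=0$.

Consider that smooth solution. It is bounded by $Ct^{-n}$, so the $L^2$ estimate gives
\begin{equation}\label{DW}
\|D_W(t)\|_2\lesssim\tau\big(t^{-n}\|D_v(t_i)\|_2+t^N\big).
\end{equation}
The base error satisfies
\[
\cL D_v+D_v\cdot\nabla v_*+\nabla\pi=f,\qquad \|f\|_2\lesssim t^{-n}\|D_W\|_2+t^N\lesssim\|D_v(t_i)\|_2+t^N .
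\]
Define
\[
X^2=\|D_v\|_2^2+2\int D_v\cdot(D_v\cdot\nabla\xi)\sim\|D_v\|_2^2 .
\]
When we differentiate $X^2$, the two terms containing $\nabla\partial_t\xi$ cancel. The term containing $\nabla\bar v$ is at most $2\|\bar v\|_\infty\|D_v\|_2\|\nabla D_v\|_2$. The terms in which $\partial_t$ falls on $D_v$ in the integral are bounded by
\[
\|\xi\|_{C^2}\|D_v\|_{H^1}\|\partial_tD_v\|_{H^{-1}}\lesssim t\|D_v\|_{H^1}\big(\|D_v\|_{H^1}+\|f\|_2\big).
\]
Here we used $\|D_v\|_\infty\lesssim1$, which is verified below. After absorbing the gradients into the dissipation, we get
\[
X'\lesssim(1+\|\bar v\|_\infty^2)X+\|f\|_2 .
\]

Let $X_i=\max_{j\le i}X(t_j)$. By \eqref{DW} and induction, $\|D_W(t_i)\|_2\le X_i+t_i^N$. Consequently
\[
X_{i+1}\le X_i\exp\Big(C\int_{t_i}^{t_{i+1}}(1+\|\bar v\|^2_\infty)\,dt\Big)+C\tau t_i^N ,
\]
and $X_i\lesssim t_i^{N+1}$. Lemma \ref{local} now gives
\[
\|(U-U_*)(t_{i+1})\|_\infty\lesssim\tau^{-n/4}t^N\ll\tau^{12n^5}.
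\]
This justifies the use of Lemma \ref{jump} and the bound on $\|D_v\|_\infty$ in the next step. The total cost is $\sum\tau^2\le t_*$.
\end{proof}

Before a cascade starts, the ambient fiber part must be removed near its starting point. We do this by a Campanato-type iteration.

\begin{lemma}[Flattening]\label{flat}
Let $\Lambda\ge1$, let $\Lambda r^{0.1}$ be small, and let $0<t_0<r^2$. Let $\|U_0\|_\infty\le\Lambda$ be the datum at time $-r^2$. Then shots in $[-r^2,0]$ of total cost $O(\Lambda^{1/n}r)$ produce a smooth solution $\bar U=(\bar v,\bar W)$ on $[0,r^2]$ with
\begin{gather}
\|\bar U\|_\infty\lesssim\Lambda,\qquad\|\bar U(t)-\Phi_{t+r^2}U_0\|_1\lesssim\Lambda r^n,\notag\\
|\bar W(t,y)|\lesssim\Lambda\Big(\frac{t+|y|^2}{r^2}\Big)^{L-1}\quad\text{for }t\ge t_0.\label{flatb}
\end{gather}
The constants do not depend on $t_0$.
\end{lemma}

\begin{proof}
We lift to $\R^n$ and put $\omega(y)=(1+|y|^2)^L$. For a small constant $\varrho$, let $r_j=\varrho^jr$ and $\Lambda_j=\varrho^{(2L-1)j}\Lambda$. We arrange inductively that
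\begin{equation}\label{camp}
|W(-r_j^2,y)|\le\Lambda_j\,\omega(y/r_j).
\end{equation}

Rescale so that $r_j=\Lambda_j=1$, and let $H_0$ be the heat evolution of $W(-1)$. Its spatial jet of order $2L-1$ at $(0,0)$ is bounded. No nonzero differential operator with constant coefficients annihilates the Euclidean heat kernel. So the jets of finitely many fixed translates of this kernel, started at time $-1$, form a basis of all such jets. This remains true if they start at consecutive times separated by a small fixed constant.

Hence we can add to $H_0$ bounded multiples of these kernels, in the directions $e\in\mathcal B$, so that the sum $H$ has zero jet at $(0,0)$. Since $H$ is caloric for $t\ge-1/2$ and $|H|\lesssim\omega$ there,
\[
|H(t,y)|\le C(|t|+|y|^2)^L,\qquad-\tfrac14\le t\le0,
\]
with $C$ independent of $\varrho$.

Fire the corresponding shots. In the original variables they have $|\mu|\lesssim\Lambda_jr_j^n$ and duration comparable to $r_j^2$. The jumps of the skeleton have size $O(\Lambda_j)$, so the skeleton stays bounded by $C\Lambda$. Thus the shots are admissible.

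In the rescaled variables, $W$ solves the heat equation with drift $O(\Lambda r)$ and potential $O(\Lambda r^2)$. The errors in \eqref{out} and the periodic images of the kernels are $o(1)\omega$ as $r\to0$. Duhamel's formula with weight $\omega$ gives $|W-H|\le\varrho^{2L}\omega$ on $[-1/4,0]$. Therefore
\[
|W(-\varrho^2,y)|\le(C+1)\varrho^{2L}\omega(y/\varrho).
\]
This is \eqref{camp} for $j+1$ if $(C+1)\varrho\le1$.

We stop once $r_j^2\le t_0$. By (F3), and since the later jumps sum to $O(\Lambda_j)$, we have $|W|\lesssim\Lambda_j\omega(y/r_j)$ for $0\le t\le r_j^2$. Taking $r_j^2\sim t+|y|^2$ gives \eqref{flatb}, which is trivial when $t+|y|^2>r^2$. The cost and the $L^1$ bound follow by summing geometric series.
\end{proof}

\section{The Induction Step}

Given a small $R$, set
\[
\Lambda=R^{-0.1-0.02/n},\qquad R_1=R^{1+10\eta},\qquad r=R^{1+0.3/n},\qquad t_*=R^{2+1/n},
\]
and $\mathcal I=[R^{n-0.1},R^{n-0.1-3\eta}]$.

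\begin{lemma}\label{one}
Assume $(P_k)$. Let $\|U_0\|_\infty\le\Lambda$ and $\varepsilon>0$, and fix $a$. In each of the two cases below there is a kicked solution $U$ starting from $U_0$ such that $D=U(R_1^2)-\Phi_{R_1^2}U_0$ satisfies
\begin{equation}\label{oneout}
\|D-G_{R_1^2}(\mm\ee_a+\mu e)\|_1\lesssim R^{n-0.1+\eta/2},\qquad\|D\|_\infty\le\Lambda/2 .
\end{equation}
\begin{itemize}
\item[(i)] $\mu=0$, and $\mm$ is prescribed with $|\mm|\in\mathcal I$.
\item[(ii)] $\mu=\pm R^{n-0.1}$ and $e\in\mathcal B$ in block $a'$ are prescribed, and $\mm$ is some element of $\mathcal I$.
\end{itemize}
The solution uses shots of total cost $O(R)$ and one further jump $J$, with $\|J\|_2\le R$ and $\|J\|_1\le\varepsilon$.
\end{lemma}

\begin{proof}
We shift time so that the datum is given at $-r^2$.

\textbf{Case (i).}
By symmetry, let $\mm>0$. Choose $T$ with $\mm(T)=\mm$. Then $T\le R^{3.9}$. Choose $t_0=2^{-j_0}t_*$ so small that the cascade of Proposition \ref{cascade} has $\|V(t_0)\|_1\le\varepsilon$ and $\|V(t_0)\|_2\le R$. Its proof shows that this can be done uniformly in $\bar v$. Let $\bar U$ be given by Lemma \ref{flat}. Parabolic smoothing gives $\bar U\in\cS(-1)$. Let $V$ be the cascade with drift $\bar v$, continued after time $2T$ by $\cL\rho=0$, and put $U_*=\bar U+V$.

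For $t\le t_*$ we have $t/r^2\le t^{0.19/n}$. By \eqref{flatb} and interpolation,
\begin{equation}\label{near}
|\bar W|+|\nabla\bar W|\le t^{N+2n}\qquad\text{for }|y|\le4\ell(t),\ t_0\le t\le t_* .
\end{equation}
Next, $V$ is negligible for $|y|\ge4\ell(t)$. Indeed, apply (F2) to $\rho$ on $(0,t]$, with $\varpi=j\log(1/t)(1-\chi(|y|/\ell(t)-2))$ and $j$ arbitrary. This weight vanishes on the supports of $\xi$ and $\cL\rho$, and $|\nabla\varpi|^2+|\Delta\varpi|\le C_j/t$. So $\rho$ is negligible in $L^1(|y|\ge3\ell)$, and interior regularity gives the pointwise bound.

By Proposition \ref{cascade}(i), the residual of $U_*$ is therefore
\[
O\big(t^{N+1}+|V|(|\bar W|+|\nabla\bar W|)\big)\le t^N .
\]
We jump by $V(t_0)$ at time $t_0$, apply Lemma \ref{track} on $[t_0,t_*]$, and then follow $\Phi$.

At time $t_*$, the difference from the free solution is $\rho\ee_a+O_{L^1}(R^{n+0.1})$. Here we used $\Lambda r^n\le R^{n+0.1}$ and the bound $O(\tau^{12n^5})$ on the tracking error from the proof of Lemma \ref{track}. The function $\rho(t_*)$ has integral $\mm(1+O(R))$ and $L^1$ norm $O(\mm)$, and it is negligible outside $|y|\le4\ell(t_*)$. By (F1), both solutions are bounded by $C(\Lambda+\mm t_*^{-n/2})\le R^{-0.7}$. We apply Lemma \ref{local}(ii) up to time $R_1^2-r^2$. The relative error in $L^1$ is
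\[
O\big(R^{0.3}+\ell(t_*)/R_1+r^2/R_1^2\big)\le R^{0.4/n}\le R^{4\eta}.
\]
Also $\|D\|_\infty\lesssim\mm R_1^{-n}\ll\Lambda$. This proves \eqref{oneout}.

\textbf{Case (ii): the target.}
Define $s$ by $|\mu|=s^{n-2+\eta}$, so that $R^{1.1}\le s\le R^{1+1/n}$. Until time $s^2$ we use the path $U_*$ of case (i), with mass $\mm_0=s^{n-2-\eta}$. Put $\tau=s^{2+\eta/100}$, $\bar t=(t-s^2)/\tau$ and
\[
\psi(t)=(1-\chi(\bar t))\,e^{-\chi(\bar t-3)\log^2s},\qquad\beta(t)=-\log^2s\;\frac d{dt}\chi(\bar t-3).
\]
Then $\psi$ increases from $0$ to $1$, and $\psi'-\beta\psi$ is negligible.

For $t\ge s^2$ we replace $\bar U$ by the solution $\hat U$ of \eqref{sys} with the extra force $\psi'P$ in the $c$-equation. Here $\hat U(s^2)=\bar U(s^2)$, and $P$ is determined together with $\hat U$ by
\[
\cL P=K(\hat w)P,\qquad P(s^2)=\mu s^{-n}\varphi^2(y/s)\,e .
\]
From now on $\cL$ has drift $\hat v$. The field $P$ stays in the two chains $(i,\pm1,\varsigma)$ of block $a'$ which contain $e$.

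We next estimate $\hat U$. The forces of these two chains on $v$ cancel for multiples of $e$, and $e\cdot Se=0$. So $Q$ preserves $\operatorname{span}\{e,\ee_{a^*}\}$. Let $\perp$ denote the projection onto the orthogonal complement of this plane. Then
\begin{equation}\label{perp}
|Q(U)^\perp|\lesssim|U||U^\perp|,\qquad|(K(w)P)^\perp|\lesssim|U^\perp||P|+|U||P^\perp| .
\end{equation}
Let $C_1\Lambda$ be four times the bound on $\bar U$. Suppose that $\|\hat U^\perp\|_\infty\le C_1\Lambda$ and $\int\|\hat U\|_\infty\le1$ up to some time $t\le t_*$. By (F1),
\[
|P|\lesssim|\mu|t^{-n/2},\qquad|\hat W|\lesssim\Lambda+|\mu|t^{-n/2},\qquad\int_{s^2}^t\|\hat U\|_\infty\lesssim s^\eta .
\]
Then \eqref{perp} gives $|P^\perp|\lesssim\Lambda s^\eta$, and Duhamel's formula gives
\[
\|\hat U^\perp\|_\infty\le C_1\Lambda/4+C\Lambda s^\eta\log(1/s).
\]
By continuity, $\hat U$ exists and obeys these bounds up to $t_*$. The same Duhamel estimate in $L^1$, applied to $P$ and to $\hat U-\bar U$, together with $\int\psi'=1$, yields
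\begin{equation}\label{pass}
\|(\hat U-\bar U)(t_*)-\mu G_{t_*}e\|_1\lesssim|\mu|\big(s^\eta\log(1/s)+st_*^{-1/2}\big)\lesssim|\mu|R^{\eta/2}.
\end{equation}

The field $\hat c-\psi P$ solves $\cL f=K(\hat w)f$. Moreover $|\cL\hat A_a|\lesssim|\hat U||\hat c-\psi P|$, because $K(\ee_a)$ vanishes on block $a'$. By (F3) at scale $\sqrt t$, both $\hat c-\psi P$ and $\hat A_a$ obey \eqref{flatb}.

\textbf{Case (ii): removal of the force $\psi'P$.}
We let block $a$ create a pulse in $A_{a^*}$ which amplifies $\psi P$. Let $\lambda=t^{-1/2-\eta/200}$, and rescale parabolically by $\lambda$ for $t\sim s^2$. By \eqref{perp}, the unknowns $\lambda^{-1}(\hat U^\perp,P^\perp)$ and $\lambda^{-2}(\hat U,P)$ solve a semilinear parabolic system with bounded coefficients. They are small by a power of $s$, which absorbs the logarithms due to $\mathbb P$. Parabolic regularity gives $\hat v=\cO(\lambda)$ and $\hat A=\cO(\lambda^2)$.

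Since $\ell(2T)\le R^{1.9}$ and $|\hat v|\lesssim\Lambda$, the scalar $\rho$ equals $\mm_0(G_t+o(s^{-n}))$ for $t\sim s^2$. We call it $\rho_1$. Thus $\rho_1\sim t^{-1-\eta/2}$ for $|y|\le5s$. Define
\begin{gather*}
B=\varsigma\beta(t)\chi(|y|/s-2),\qquad\zeta_j=\chi(|y|/s-1-j)\,\chi(|\bar t-\tfrac72|+1-j),\quad j=2,3,\\
\theta_\kappa=e^{-(1-\zeta_2)\log^2t}\Big(\lambda^4-\frac{\varsigma_\kappa\cL B}{4n}\Big)^{1/2},
\end{gather*}
where $\varsigma_\kappa$ is the last entry of $\kappa$. This makes sense because $\cL B=o(\lambda^4)$.

Apply Lemma \ref{chain} on $[s^2,2s^2]$ with $w=\hat w+B\ee_{a^*}$, $\zeta=\zeta_3$, $\sigma=0$, $\nu=1+\eta/2$ and $\delta=\eta/4$. Its hypotheses hold because $\theta_\kappa\lesssim\lambda^2$ and $\mathcal R=\cO(\lambda^6)$. The resulting chains exert the force $\cL B$ on $A_{a^*}$ and no force on $v$. The correction $\rho'$ has $L^1$ norm $o(\mm_0)$. We continue $\rho$ by $\cL\rho=0$, and set
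\[
V=(0,\rho\ee_a+B\ee_{a^*},c),\qquad U_*=\hat U+V\qquad(t\ge s^2).
\]
The residual of $U_*$ is
\[
(\psi'-\varsigma B\psi)P+O\big(t^{N+1}+|V|(|\hat c-\psi P|+|\hat A_a|)\big).
\]
The last term is $O(t^{N+1})$, as in case (i). The first term is negligible for $|y|\le2s$, where $\varsigma B=\beta$. It is also negligible for $|y|\ge2s$. Indeed, it vanishes for $\bar t\ge4$, and before that time (F2) shows that $P$ is negligible there, since $\tau\log^2s\ll s^2$.

Thus Lemma \ref{track} applies on $[t_0,t_*]$. We conclude as in case (i), using \eqref{pass} and $\mm=\int\rho(t_*)=\mm_0(1+o(1))\in\mathcal I$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
For $k=0$, a single jump $\mu G_{R^2}(\cdot-y_0)e$ at time $R^2$ suffices. Assume $(P_k)$. We prove $(P_{k+1})$ at a given scale $\bar R\le R_0$. We may take $y_0=0$ and $\mu\neq0$. Define $R\le\bar R$ by $|\mu|=R^{n-0.1}$.

If $e=\ee_a$, apply Lemma \ref{one}(i) with $\mm=\mu$. If $e$ is in block $a'$, apply Lemma \ref{one}(ii), and then Lemma \ref{one}(i) with the opposite mass $-\mm$. The second application is allowed because $2R^{-0.1}+\Lambda/2\le\Lambda$. For $t\sim R^2$,
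\[
\|\mm(G_t-G_{t-R_1^2})\|_1\lesssim|\mu|R^{17\eta}.
\]
In both cases, Lemma \ref{local} shows that $D(t)=U(t)-\Phi_tU_0$ satisfies
\begin{equation}\label{dy}
\|D(t)-\mu G_te\|_1+t^{n/2}\|D(t)-\mu G_te\|_\infty\lesssim|\mu|(R^{\eta/2}+t^{0.4})
\end{equation}
at $t=R^2$.

We extend \eqref{dy} to $t=\bar R^2$ over dyadic intervals. On each of them, both solutions are bounded by $C(\bar R^{-0.1}+|\mu|t^{-n/2})\le t^{-0.1}$. So the $L^1$ error grows by $O(|\mu|t^{0.4})$, and these increments sum geometrically. The $L^\infty$ bound follows from Lemma \ref{local}(ii). This gives \eqref{out} at scale $\bar R$.

The shots we used have
\[
\sum|\mu_i|^{1/n}\lesssim R=R^{0.1/n}|\mu|^{1/n}.
\]
For small $R_0$ the left side is at most $|\mu|^{1/n}/4$, and hence $\sum|\mu_i|\le|\mu|/4$. There are at most two further jumps. Taking $\varepsilon=2^{-k-3}|\mu|$ in Lemma \ref{one} gives \eqref{cost} with $k+1$. No smallness condition on $R_0$ depended on $k$.
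\end{proof}

\section{Compactness and nontriviality}

\begin{lemma}\label{compact}
Let $U_k$ be kicked solutions on $[0,T]$ with the same datum $U_0$. Suppose that $\sum\|J\|_2\le C_0$, and that $\sum\|J\|_1\to0$ as $k\to\infty$. Then a subsequence converges weakly in $L^2$, at every time, to a solution of \eqref{sys} with datum $U_0$. The limit extends to an energy-class solution with $\|U(t)\|_2\le\|U_0\|_2+C_0$.
\end{lemma}

\begin{proof}
The energy identity between jumps gives
\[
\|U_k(t)\|_2^2+2\int_0^t\|\nabla U_k\|_2^2\le(\|U_0\|_2+C_0)^2 .
\]
Subtract from $U_k(t)$ the sum of its jumps up to time $t$. This sum tends to zero uniformly in $H^{-n}$, and the remainder is uniformly Lipschitz in time with values in $H^{-n}$. So a subsequence of $U_k$ converges uniformly in $H^{-n-1}$. By interpolation it converges strongly in $L^2_{t,y}$. We can therefore pass to the limit in the quadratic terms, while the jumps vanish in distributions. The limit is weakly continuous and has datum $U_0$. After time $T$ we continue it by a Galerkin solution of \eqref{sys}, which exists because $U\cdot Q(U)=0$ and $\Gamma\ge0$.
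\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $V$ be the cascade of Proposition \ref{cascade} with $\bar v=0$ and $T$ small. Let $U_k$ vanish before $t_0=2^{-k}T$ and jump to $V(t_0)$ at that time. On $[t_0,T]$, let it be given by Lemma \ref{track} with $U_*=V$, using $(P_k)$. For large $k$,
\[
\sum\|J\|_2\le2\sqrt T+T,\qquad\sum\|J\|_1\le\|V(t_0)\|_1+2^{-k}\to0 .
\]
Lemma \ref{compact} gives an energy-class solution $U$ with zero datum and $\sup_t\|U(t)\|_2\le3\sqrt T$. The bound $\|U(t)-V(t)\|_\infty\le t$ at the times $t=2^{-j}T$ passes to the weak limit. Hence
\[
\lim_{j\to\infty}\|U(2^{-j}T)\|_2^2=\cE_0>0 .
\]
The corresponding invariant field solves \eqref{NS}, and its $L^2(M)$ norm is a fixed multiple of $\|U\|_2$. It remains to choose $T$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Choose a small $R$ with $R^2\le T$ and $\|U_0\|_\infty\le R^{-0.1}$. For each $j\ge0$, apply Proposition \ref{key} with $\mu=2^{-j}R^n$, and let $k\to\infty$ by Lemma \ref{compact}. The limit $U^j$ still satisfies \eqref{out}. So $\|U^j(R^2)-\Phi_{R^2}U_0\|_1$ lies between $(1-R^{\eta/4})2^{-j}R^n$ and $(1+R^{\eta/4})2^{-j}R^n$. These intervals are disjoint, and hence the solutions are distinct.
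\end{proof}

\end{document}
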